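\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathcal E}
\newcommand{\HH}{\mathcal H}
\newcommand{\CC}{\mathcal C}
\newcommand{\OO}{\mathcal O}
\newcommand{\TT}{\mathcal T}
\newcommand{\UU}{\mathcal U}
\newcommand{\ve}{\varepsilon}

\title{\bf Stability of ODE Blow-up for the Wave Equation\\ at Critical Regularity, in All Dimensions\\ and without Symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\addtocounter{section}{-1}

\begin{abstract}
We prove that the ODE blow-up of $u_{tt}-\Delta u=|u|^{p-1}u$ is stable under non-symmetric perturbations that are small only in the scaling-critical Sobolev norm. The result covers the energy-critical equation in every dimension $n\ge3$, and all superconformal odd powers in every dimension $n\ge2$. At each point of the blow-up surface the solution approaches the Lorentz orbit of the ODE solution. Outside a set of Hausdorff dimension zero it converges to a single element of that orbit, in the critical norm and at a power rate.
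\end{abstract}

\section{Introduction and Statement of Results}

This paper is devoted to the real solutions of the focusing wave equation
\begin{equation}\label{NLW}
\Box u:=u_{tt}-\Delta u=f(u),\qquad f(u):=|u|^{p-1}u,\qquad z=(t,x)\in\R^{1+n}.
\end{equation}
We write $u[t]:=(u(t,\cdot),u_t(t,\cdot))$ and
\[
a:=\frac2{p-1},\qquad \kappa:=(a(a+1))^{\frac1{p-1}},\qquad s:=\frac n2-a,\qquad q:=\frac{n+1}a .
\]
The scaling $u\mapsto\varrho^au(\varrho z)$ preserves the equation, the norm of the data in $\dot H^s\times\dot H^{s-1}$, and the norm of the solution in $L^q(\R^{1+n})$. For $p>1+4/(n-1)$, the regularity $s$ is the lowest one at which the Cauchy problem can be well posed \cite{LS}.

The simplest singular solution is $\kappa(1-t)^{-a}$. The Poincar\'e group turns it into the family of \emph{profiles}
\[
U_{z_0,\beta}(z):=\kappa\,\ell_\beta(z-z_0)^{-a},\qquad
\ell_\beta(t,x):=\frac{\beta\cdot x-t}{\sqrt{1-|\beta|^2}},\qquad |\beta|<1 .
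\]
Computations \cite{BCT} suggest that this is the generic form of blow-up. Its stability without symmetry is known in norms stronger than the critical one. We refer to Merle and Zaag \cite{MZ} for subconformal powers, to Donninger and Sch\"orkhuber \cite{DS} for $n=3$ and $H^2\times H^1$, and to Ostermann \cite{Os} for all $n$ and $p$ and integer regularity above $n/2$. Kadar and Li \cite{KL} treat entire blow-up surfaces in spaces of high regularity.

The first theorem at the critical regularity is due to Donninger \cite{Do}. For $n=3$, $p=5$ and \emph{radial} perturbations of size $\ve$ in $H^1\times L^2$, he found $T$ near $1$ such that
\[
\int_0^T\|u(t,\cdot)-\kappa(T-t)^{-1/2}\|^2_{L^\infty(|x|<T-t)}\,dt\le C\ve^2 .
\]
Donninger and Rao \cite{DR} treated the energy-critical equation for $n=5$, and Wallauch \cite{W1} did so for $3\le n\le6$. Wallauch \cite{W2} also obtained the critical result for the quintic equation in higher dimensions, and Bringmann \cite{Br} considered random perturbations. All these works assume radial symmetry. Its removal is discussed in the introduction of \cite{Do}, where two obstacles are named: the failure of the endpoint Strichartz estimate, and the reliance on ODE asymptotics for the resolvent.

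We replace the resolvent by an integral transform. The linearization of \eqref{NLW} at $U:=\kappa|t|^{-a}$, $t<0$, is
\begin{equation}\label{lin}
\Box\phi=V\phi,\qquad V:=\lambda(\lambda+1)t^{-2},\qquad\lambda:=a+1 .
\end{equation}
The substitution $t=-e^{-\tau}$, $\phi=e^{-\tau/2}\psi$ gives
\[
\psi_{\tau\tau}-e^{-2\tau}\Delta\psi=(\lambda+\tfrac12)^2\psi,
\]
which is a Klein--Gordon equation in de~Sitter spacetime. Yagdjian and Galstian \cite{YG1} represented its solutions for $\lambda=-1/2$ as time integrals of free waves against a hypergeometric kernel; see \cite{YG2} for the massive case. We use this idea in a dilation invariant form, which is an operator of Buschman--Erd\'elyi type \cite{Bu}. It acts on the time variable alone, so neither symmetry nor dimension plays any role.

Throughout the paper we assume that
\begin{equation}\label{hyp}
n\ge2,\qquad p>1+\frac4{n-1},\qquad f\in C^L(\R)\ \text{ for some integer }L>s-\frac12 .
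\end{equation}
The last condition is automatic if $p$ is an odd integer, if $n\le6$, or if $s<3/2$. In particular, it holds for the energy-critical power in every dimension. We consider the data
\begin{equation}\label{data}
u[0]=(\kappa,a\kappa)+\varphi,\qquad
\sup_{x_0}\|\varphi\|_{H^s\times H^{s-1}(|x-x_0|<1)}\le\ve .
\end{equation}
This includes small $\varphi\in\dot H^s\times\dot H^{s-1}$ and, after an extension, perturbations given only in a ball.

Let $I(z)$ be the part of the open backward light cone of $z$ that lies in $t>0$. A \emph{past set} is an open set that contains the backward cone of each of its points, within the region under consideration. A solution in a past set is a function that belongs to $L^q(I(z))$ and satisfies Duhamel's formula in $I(z)$ for each point $z$ of the set. Solutions are unique (Section~\ref{S2}). Hence there is a maximal one, defined in a set $\{0<t<T(x)\}$. We denote by $\operatorname{dist}(\beta,\beta')$ the relative rapidity of two velocities.

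The first theorem describes \emph{every} point of the blow-up surface.

\begin{theorem}\label{T1}
Assume \eqref{hyp}. There are $\ve_0,C>0$ such that, for data \eqref{data} with $\ve\le\ve_0$, one has $|T(x_0)-1|\le C\ve$ for all $x_0\in\R^n$. For each $z_*=(T(x_0),x_0)$ there are velocities $\beta_0=0,\beta_1,\beta_2,\dots$ such that
\[
\sum_{k\ge0}\operatorname{dist}(\beta_k,\beta_{k+1})^2\le C\ve^2,\qquad
\sum_{k\ge0}\|u-U_{z_*,\beta_k}\|^q_{L^q(I_k\setminus I_{k+1})}\le C\ve^q .
\]
Here the sets $I_k:=\{z\in I(z_*):\ell_{\beta_k}(z-z_*)<2^{1-k}\}$ decrease from $I_0=I(z_*)$ and shrink to the vertex $z_*$.
\end{theorem}

The profile itself has norm comparable to $1$ in each $L^q(I_k\setminus I_{k+1})$, so it is the leading term. For symmetric data no boost is needed.

\begin{corollary}\label{Cor}
If, in addition, $\varphi$ is even with respect to $x_0$, then
$\|u-\kappa(T(x_0)-t)^{-a}\|_{L^q(I(z_*))}\le C\ve$.
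\end{corollary}

For the energy-critical equation with $n\ge7$, we know of no earlier result of this kind even for radial data. The second theorem gives asymptotic stability in the critical norm.

\begin{theorem}\label{T2}
Under the assumptions of Theorem~\ref{T1} there is a set $\Sigma\subset\R^n$ of Hausdorff dimension zero with the following property. If $x_0\notin\Sigma$, then $T$ is differentiable at $x_0$, the vector $\beta:=\nabla T(x_0)$ satisfies $|\beta|<1$, and there are $C_0,\alpha>0$ such that the functions
$y_\varrho(z):=\varrho^a(u-U_{z_*,\beta})(z_*+\varrho z)$ obey
\begin{equation}\label{rate}
\|y_\varrho[-1]\|_{H^s\times H^{s-1}(|x|<1)}+\|y_\varrho\|_{L^q(|x|<-t<1)}\le C_0\varrho^\alpha,
\qquad0<\varrho\le T(x_0).
\end{equation}
Moreover, let $d>0$ and let $\ve$ be small in terms of $d$. Then one has $|\beta|\le C_d\sqrt\ve$, and can take $\alpha=\alpha(d)$ and $C_0=C_d\sqrt\ve$, outside a set whose $d$-dimensional Hausdorff content in each unit ball is at most $C_d\ve$.
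\end{theorem}

We do not claim that $\Sigma$ is empty. The increments of $\beta_k$ in Theorem~\ref{T1} are only square summable, so the proof has to allow $|\beta_k|\to1$. This is the main difficulty, since smallness in $\dot H^s$ does not survive large boosts. We overcome it by showing that, apart from the Lorentz invariant $\dot H^{1/2}$ norm, regularity is needed in only $n-1$ directions, and that these directions may change from one frequency to the next. Comparing a solution with a new profile at each scale is the improvement of flatness method of geometric regularity theory. The frequency envelopes that we use are due to Tao \cite{Tao}.

Section~\ref{S1} contains the integral transform and the expansion of the solutions of \eqref{lin}. In Section~\ref{S2} we collect linear and nonlinear estimates. In Section~\ref{S3} we develop a small data theory that is uniform with respect to a sequence of Lorentz frames. Theorem~\ref{T1} and Corollary~\ref{Cor} are proved in Section~\ref{S4}, and Theorem~\ref{T2} in Section~\ref{S5}.

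\section{The Integral Transform. Solutions of the Linearized Equation}\label{S1}

We set
\[
r:=\frac{2(n+1)}{n-1},\qquad r':=\frac{2(n+1)}{n+3},\qquad
\sigma:=s-\frac12=(n+1)\Big(\frac1r-\frac1q\Big)\in(0,L),
\]
and $\HH:=\dot H^{1/2}\times\dot H^{-1/2}(\R^n)$. For a Lipschitz domain $B$ of spacetime let
\[
Z(B):=H^s(B)\cap B^\sigma_{r,2}(B).
\]
The two spaces on the right are the real interpolation spaces, with parameters $(\sigma/L,2)$, of the pairs $(H^{1/2},H^{L+1/2})$ and $(L^r,W^{L,r})$. One has $Z(B)\subset L^q(B)$; see \cite{BL}. A \emph{free wave} is a solution of $\Box g=0$.

Let $P_\lambda(w)=F(-\lambda,\lambda+1;1;\frac{1-w}2)$ be the Legendre function. For $\tau\le t<0$ define
\[
K(t,\tau):=-\partial_\tau P_\lambda(\tau/t),\qquad
\TT g(t):=g(t)+\int_{-\infty}^tK(t,\tau)g(\tau)\,d\tau .
\]
Since $\lambda>1$, one has $P_\lambda(w)=cw^\lambda+O(w^{\lambda-2})$ as $w\to\infty$, and this expansion can be differentiated. Thus, for $\tau\le2t$,
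\begin{equation}\label{Kexp}
K=c\lambda|t|^{-\lambda}|\tau|^{\lambda-1}+K_1,\qquad
|\partial_\tau^j(t\partial_t)^lK_1|\le C_{j,l}|t|^{2-\lambda}|\tau|^{\lambda-3-j}.
\end{equation}

\begin{lemma}\label{Jost}
The oscillatory integrals $J_\pm:=\TT e^{\pm it}$ solve $J''+J=VJ$. The functions $J_\pm-e^{\pm it}$ and their first derivatives are $O(1/|t|)$ for $t\le-1$.
\end{lemma}

\begin{proof}
Legendre's equation says that $P_\lambda(\tau/t)$ is annihilated by $\partial_t^2-\partial_\tau^2-V(t)$. Hence so is $K$. Also $P_\lambda'(1)=\lambda(\lambda+1)/2$ gives $2\frac d{dt}K(t,t)=V$. Two integrations by parts now show that $(\partial_t^2-V)\TT g=\TT g''$ if $g$ vanishes near $-\infty$.

We apply this to $e^{\pm it}$, cut off smoothly at $|t|\sim R$. The terms with derivatives of the cutoff tend to zero as $R\to\infty$, by \eqref{Kexp} and repeated integration by parts. The last assertion follows by integrating by parts in $J_\pm-e^{\pm it}=\int_1^\infty P_\lambda'(w)e^{\pm itw}dw$ and in its derivative.
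\end{proof}

For an affine function $\pi(x)=\pi_0+\beta\cdot x$ with small $|\pi|:=|\pi_0|+|\beta|$, let $U_\pi$ be the profile that is singular on the plane $t=\pi(x)$. On compact subsets of $t<0$ we have, with all derivatives,
\begin{equation}\label{Upi}
U_\pi=U-a\kappa\,\pi(x)|t|^{-\lambda}+O(|\pi|^2).
\end{equation}
On a fixed ball, each Lebesgue or Sobolev norm of $U_\pi-U_{\pi'}$ is comparable to $|\pi-\pi'|$. We write
\[
g^{i,\zeta}(z):=2^{-ia}g\big((0,\zeta)+2^{-i}z\big),\quad
W:=\{-2<t<-\tfrac18,\ |x|<4\},\quad B^*:=\{|z|<40\}.
\]

\begin{proposition}\label{Plin}
Let $\phi$ solve \eqref{lin} with $\phi[-1]\in\HH$. There is a free wave $g$, whose data are obtained from $\phi[-1]$ by a matrix Fourier multiplier bounded in $\HH$, with the following property. For $|\zeta|\le1$ and $J\ge6$ there is an affine function $\pi$ with $|\pi|\le C_J\|\phi[-1]\|_\HH$ such that, for $X=L^r$ and for $X=Z$,
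\[
\big\|(\phi+a\kappa\pi|t|^{-\lambda})^{J,\zeta}\big\|_{X(W)}
\le C\Big(\|g^{J,\zeta}\|_{X(B^*)}+\sum_{i=1}^J2^{i-J}\|g^{i,\zeta}\|_{L^1(B^*)}+2^{-J}\|\phi[-1]\|_\HH\Big).
\]
The constant $C$ does not depend on $J$.
\end{proposition}

\begin{proof}
By dilation invariance, $\TT e^{\pm it|\xi|}=J_\pm(t|\xi|)$. By Lemma~\ref{Jost} the fundamental matrix of $J_\pm$ and its inverse are bounded for $t\le-1$. Hence the part of $\phi$ with frequencies $|\xi|\ge1$ equals $\TT g$, where $g$ is a free wave as in the statement, with frequencies $|\xi|\ge1$.

For $|\xi|\le1$ we use the Frobenius expansion at $t=0$. Its exponents $-\lambda$ and $\lambda+1$ differ by more than $2$. So the low frequency part of $\phi$ has the form
\begin{equation}\label{form}
|t|^{-\lambda}\big(A(x)+t^2A'(t,x)\big),
\end{equation}
where $A$, $A'$ and all their derivatives with respect to $\partial_x$ and $t\partial_t$ are $O(\|\phi[-1]\|_\HH)$.

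Insert in $\TT g$ a smooth dyadic partition $1=\chi_0(\tau)+\sum_{i=1}^{J-5}\chi(2^i\tau)+\chi_*(2^J\tau)$. The functions $\chi_0,\chi,\chi_*$ are supported in $|\tau|\ge\frac12$, $\frac12\le|\tau|\le2$, $|\tau|\le32$, respectively. By \eqref{Kexp} and integration by parts in $\tau$, the term with $\chi_0$ also has the form \eqref{form}. In both expressions of this form we subtract from $A$ its Taylor polynomial of degree one at $\zeta$. After rescaling, the remainder is $O(2^{-J}\|\phi[-1]\|_\HH)$ on $W$ with all derivatives, because $\lambda-a-2=-1$.

If $\psi\in C_0^\infty$, then $\Delta^l\int\psi g\,d\tau=\int\psi^{(2l)}g\,d\tau$ for every $l$. By interior elliptic regularity, all derivatives of such an average are locally bounded by a local $L^1$ norm of $g$. We apply this to $g^{i,\zeta}$ and use \eqref{Kexp}. The term with $\chi(2^i\tau)$ then has the form \eqref{form} with
\[
|\partial_x^\gamma A|+2^{-2i}|\partial_x^\gamma(t\partial_t)^lA'|
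\le C_{\gamma,l}\,2^{i(|\gamma|-1)}\|g^{i,\zeta}\|_{L^1(B^*)},\qquad|x-\zeta|\le2^{-i}.
\]
After the Taylor polynomial is subtracted, its rescaled contribution is $O(2^{i-J}\|g^{i,\zeta}\|_{L^1(B^*)})$ with all derivatives.

Let $-a\kappa\pi$ be the sum of all the subtracted polynomials. What is left is $g$ itself and the term with $\chi_*$. After rescaling, this is the identity plus a fixed Volterra operator with smooth kernel, applied to $g^{J,\zeta}$. Such an operator is bounded in the Sobolev spaces of integer order and, by interpolation, from $X(B^*)$ to $X(W)$.
\end{proof}

\section{Some Estimates for the Wave Operator and the Nonlinear Terms}\label{S2}

Let $\E$ be the convolution with the forward fundamental solution of $\Box$. Strichartz's inequality \cite{St,LS} states that
\begin{equation}\label{Str}
\|w\|_{L^r}+\sup_t\|w[t]\|_\HH\le C\big(\|g[0]\|_\HH+\|F\|_{L^{r'}}\big),\qquad w=g+\E F,\quad\Box g=0 .
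\end{equation}
The quantity $\|g[0]\|_\HH$ is Lorentz invariant.

Note that $1/r'-1/r=2/(n+1)=(p-1)/q$. Suppose that $w=\E(bw)$ in a past set, with $w\in L^r$ and $b\in L^{(n+1)/2}$ there. Then $w=0$, as one sees by applying \eqref{Str} on finitely many time intervals on which $b$ is small. This gives all the uniqueness statements used below.

Write $x=(x_1,x')$ and $D'=-i\nabla_{x'}$. Let $P'_M=\psi(D'/M)$, where $\psi\in C_0^\infty$ equals $1$ in the unit ball. We introduce the Poincar\'e invariant norm
\[
\|g\|_S:=\|g\|_{L^r}+\sup_\Lambda\|(g\circ\Lambda)[t]\|_{L_t^\infty\HH}
+\sup_{\Lambda,\,M>0}M^{-\sigma-a/2}\|P'_M(g\circ\Lambda)\|_{L^{2q}},
\]
where $\Lambda$ runs through the proper orthochronous Lorentz group. The scaling $g\mapsto\varrho^ag(\varrho z)$ multiplies this norm by $\varrho^{-\sigma}$.

\begin{lemma}\label{LS}
For a free wave $g$ and $r<\rho<\infty$,
\begin{equation}\label{aniso}
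\|g\|_{L^\rho}\le C\big\||D'|^{(n+1)(1/r-1/\rho)}g[0]\big\|_\HH .
\end{equation}
Moreover, $\|g+\E F\|_S\le C(\|g[0]\|_\HH+\|F\|_{L^{r'}})$.
\end{lemma}

\begin{proof}
Suppose first that the spectrum of $g$ lies on one half of the light cone and in $|\xi'|\sim1$. Split $g$ into the pieces $|\xi_1|\lesssim1$ and $\pm\xi_1\sim2^j$, $j\ge1$. A boost in the direction $x_1$ maps each piece to a wave with $|\xi|\sim1$. For that wave, \eqref{Str} and Bernstein's inequality bound the $L^\rho$ norm by the $\HH$ norm. Both norms are invariant under the boost. The Littlewood--Paley inequality in $x_1$ sums the pieces. Scaling and the Littlewood--Paley inequality in $x'$ then give \eqref{aniso}.

Combining \eqref{aniso} with \eqref{Str}, and using the Christ--Kiselev lemma \cite{CK}, which permits the restriction of a time integral to the past when $r'<\rho$, we obtain
\begin{equation}\label{anisoF}
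\|P'_M\E F\|_{L^\rho}\le CM^{(n+1)(1/r-1/\rho)}\|F\|_{L^{r'}}.
\end{equation}
Take $\rho=2q$ and recall that $\E$ commutes with Lorentz transformations.
\end{proof}

For $h\in\R^{1+n}$ let $\Delta_hg:=g(\cdot+h)-g$ and
\[
\omega_X(g,h):=\sup_{0<\tau\le1}\|\Delta^L_{\tau h}g\|_X,\qquad\omega_\rho:=\omega_{L^\rho}.
\]
We fix $\nu:=\min\{p+1-\lceil p\rceil,1/a\}\in(0,1]$ and define $r_1\in(r',2]$ by $1/r_1=1/r'-\nu/q$.

\begin{lemma}\label{Lsm}
There is $\mu\in(0,1]$ such that, for $F$ supported in a fixed bounded set, $|h|\le1$ and $M\ge1$,
\[
\omega_S(\E F,h)\le CM^{-\mu}\omega_{r_1}(F,h)+C(M|h|)^L\|F\|_{L^{r_1}}.
\]
\end{lemma}

\begin{proof}
We first show that
\begin{equation}\label{gain}
\|\Delta_h\E F\|_S\le C|h|^\mu\|F\|_{L^{r_1}}.
\end{equation}
The part of $\E F$ with $|\xi|\sim2^j$ is $O(2^{-j/2}\|F\|_{L^2})$ in $L^r$, and its spacetime gradient is $O(2^{j/2}\|F\|_{L^2})$. Hence $\|\Delta_h\E F\|_{L^r}\le C|h|^{1/2}\|F\|_{L^2}$. Interpolation with \eqref{Str} settles the first term of the norm $S$. The third term follows by H\"older's inequality from the first and from \eqref{anisoF} with $\rho=4q$.

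By duality, the second term is bounded by the supremum of $|\int F\,\Delta_{-h}(1_Pg)|$. Here $P$ is the past of a spacelike hyperplane and $g$ is a free wave with $\|g[0]\|_\HH\le C$. The function $\Delta_{-h}(1_Pg)$ is bounded in $L^r$. On a bounded set its $L^2$ norm is $O(|h|^{1/2}+|h|^{1/2-1/r})$, since $1_P$ and its translate differ there on a set of measure $O(|h|)$. The exponent dual to $r_1$ lies in $[2,r)$, and \eqref{gain} follows.

Now let $F_M$ be a mollification of $F$ at the scale $1/M$. Apply \eqref{gain} to $\Delta^L_{\tau h}F$ to estimate the contribution of $F-F_M$, and apply Lemma~\ref{LS} to $\Delta^L_{\tau h}F_M$.
\end{proof}

For a smooth positive function $\UU$ we set
\[
G_\UU(y):=f(\UU+y)-f(\UU)-f(y),\qquad H_\UU(y):=f(\UU+y)-f(\UU)-f'(\UU)y .
\]
The subscript is omitted when $\UU=U$.

\begin{lemma}\label{LM}
Let $y\in L^r\cap L^q$. Then, for all $h$,
\begin{equation}\label{Moser}
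\omega_{r'}(f(y),h)\le C\|y\|_{L^q}^{p-1}\omega_r(y,h).
\end{equation}
Let $\chi\in C_0^\infty$, and let $\UU$ be smooth and positive near its support. There is a ball $B_\chi\supset\operatorname{supp}\chi$ such that, for $\|y\|_{L^q}\le1$ and $|h|\le1$,
\begin{align*}
\omega_{r_1}(\chi G_\UU(y),h)&\le C\big(\omega_r(y,h)+|h|^L\|y\|_{L^r(B_\chi)}\big),\\
\omega_{r'}(\chi H_\UU(y),h)&\le C\|y\|_{L^q}^\nu\big(\omega_r(y,h)+|h|^L\|y\|_{L^r(B_\chi)}\big).
\end{align*}
The norms $\|\chi G_\UU(y)\|_{L^{r_1}}$ and $\|\chi H_\UU(y)\|_{L^{r'}}$ obey the same bounds with the parentheses replaced by $\|y\|_{L^r(\operatorname{supp}\chi)}$.
\end{lemma}

\begin{proof}
Let $\partial_h=h\cdot\nabla$, and let $y^\flat$ be the Steklov mean of $y$ of order $L$ along $h$ \cite[Ch.~6]{DL}. It is the convolution of $y$ with a measure of bounded mass on the segment $[0,Lh]$, and
\[
\|y-y^\flat\|_{L^\rho}+\|\partial_h^Ly^\flat\|_{L^\rho}\le C\omega_\rho(y,h).
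\]
Leibniz's rule and interpolation of derivatives on unit segments parallel to $h$ give
\begin{equation}\label{mult}
\omega_\rho(\chi y,h)\le C\omega_\rho(y,h)+C|h|^L\|y\|_{L^\rho(B_\chi)},\qquad|h|\le1 .
\end{equation}

For $F\in C^L(\R)$ we have
$\omega_\rho(F(y),h)\le C\|F(y)-F(y^\flat)\|_{L^\rho}+\|\partial_h^LF(y^\flat)\|_{L^\rho}$.
The last derivative is a sum of terms $F^{(j)}(y^\flat)\prod_{i=1}^j\partial_h^{l_i}y^\flat$ with $\sum l_i=L$. The Gagliardo--Nirenberg inequality on lines parallel to $h$, followed by H\"older's inequality, yields
\[
\Big\|\prod_{i=1}^j\partial_h^{l_i}y^\flat\Big\|_{L^\rho}\le C\|y\|_{L^q}^{j-1}\omega_r(y,h),\qquad
\frac1\rho=\frac1r+\frac{j-1}q .
\]
By \eqref{hyp}, either $L<p$ or $f$ is a polynomial. So only $j\le p$ occurs below. The bound $|f^{(j)}(y)|\le C|y|^{p-j}$ now gives \eqref{Moser}.

By homogeneity, $G_\UU(y)=\UU^pG_1(y/\UU)$ and $H_\UU(y)=\UU^pH_1(y/\UU)$. In view of \eqref{mult}, we may assume that $\UU=1$ and that $y$ has compact support. For $1\le j\le L$ we have $|G_1^{(j)}(y)|\le C(1+|y|)^{p-j-\nu}$ if $j<p$, with a nonnegative exponent, and $G_1^{(j)}=0$ otherwise. Also $|H_1'(y)|\le C|y|^\nu(1+|y|)^{p-1-\nu}$, and $|H_1^{(j)}(y)|\le C(1+|y|)^{p-j}$ for $j\ge2$. H\"older's inequality completes the proof.
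\end{proof}

We shall also need the following form of the standard local estimates. Let $\E_V$ be the forward solution operator of $\Box-V$ in a fixed compact time interval in $t<0$.

\begin{lemma}\label{Lloc}
For sources supported in a fixed bounded set, both $\E$ and $\E_V$ map
\[
W^{l,r'}+H^{l-1/2}\to W^{l,r}_{\rm loc}\cap H_{\rm loc}^{l+1/2}\quad(l=0,1,\dots),\qquad
B^\sigma_{r',2}+H^{s-1}\to Z_{\rm loc}\cap L^\infty_t(H^s\times H^{s-1}),
\]
where the last space refers to the Cauchy data. At a fixed time after the support of a source in $H^{-1/2}$, the Cauchy data are bounded in $\HH$.
\end{lemma}

\begin{proof}
Let $F\in H^{\theta-1}(\R^{1+n})$, $\theta\ge1/2$. Invert $\Box$ where the time frequency exceeds $2\langle\xi\rangle$, and cut off in time near the support of $F$. This gives $F=\Box e+F_1$ with $e\in H^{\theta+1}(\R^{1+n})$ and $F_1\in L^2_tH^{\theta-1}_x$. To $e$ we apply the Sobolev and trace theorems. To $F_1$, and to sources in $L^{r'}$, we apply the energy inequality and \eqref{Str}. The smooth potential is handled by Gronwall's inequality. Differentiation of the equation and interpolation give the remaining cases. Compactly supported data in $H^{1/2}\times H^{-1/2}$ belong to $\HH$, since $n\ge2$.
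\end{proof}

\section{Small Solutions along a Sequence of Lorentz Frames}\label{S3}

Fix
\[
\eta:=\tfrac1{20}\min\{a,\ \sigma,\ \mu(L-\sigma)/L\},\qquad\vartheta:=\eta/n .
\]
A \emph{chain} is a sequence of Lorentz transformations $(\Lambda_i)_{i\in\mathbb Z}$ with $\Lambda_i=\mathrm{Id}$ for $i\le0$ and $\|(\Lambda_i^{-1}\Lambda_{i+1})^{\pm1}\|\le2^\vartheta$. The norms of vectors and matrices are Euclidean. \emph{No constant in this section depends on the chain.} We define
\[
\OO_i:=\{h:|h|^2+|\Lambda_i^{-1}h|^2\le4^{-i}\},\qquad
c_i(g):=2^{i\sigma}\sup_{h\in\OO_i}\omega_S(g,h).
\]
These ellipsoids satisfy
\begin{equation}\label{nest}
\tfrac14\OO_i\subset\OO_{i+1}\subset2^{\vartheta-1}\OO_i .
\end{equation}
Let $\Pi_i$ be an $(n-1)$-dimensional subspace of $\{t=0\}\cap\Lambda_i\{t=0\}$. For $h\in\Pi_i$, both $|h|$ and $|\Lambda_i^{-1}h|$ equal the Minkowski length of $h$. Thus $\OO_i$ contains the disc of radius $2^{-i-1}$ in $\Pi_i$, however large $\Lambda_i$ is.

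\begin{lemma}\label{Lemb}
Every $g\in S$ can be written as $g=\sum_{i\in\mathbb Z}g_i$, where $\|g_i\|_S\le C2^{-i\sigma}c_i(g)$ and the spectrum of $g_i$ lies in four times the polar set of $\OO_i$. Moreover,
\[
\|g\|_{L^q}\le C\|c(g)\|_{\ell^q}.
\]
\end{lemma}

\begin{proof}
Take a Schwartz function with integral one and spectrum in the unit ball. Let $k_i$ be its image, with the same integral, under a linear map of the unit ball onto $\OO_i$. Define $Q_i$ by
\[
g-Q_ig=(-1)^L\int k_i(h)\Delta_h^Lg\,dh .
\]
The spectrum of $Q_ig$ lies in the polar set of $\OO_i$. Since $\omega_S(g,\tau h)\le(1+\tau)^L\omega_S(g,h)$, we have $\|g-Q_ig\|_S\le C2^{-i\sigma}c_i(g)$. Set $g_i:=Q_{i+1}g-Q_ig$. The series converges to $g$ in $L^r$.

The frequencies of $g_i$ along $\Pi_i$ are $O(2^i)$. By the definition of $S$,
\begin{equation}\label{pieces}
\|g_i\|_{L^r}\le C2^{-i\sigma}c_i(g),\qquad\|g_i\|_{L^{2q}}\le C2^{ia/2}c_i(g).
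\end{equation}
Now use the $J$-method for $(L^r,L^{2q})_{\theta,q}=L^q$ with $\theta=\sigma/(\sigma+a/2)$.
\end{proof}

A \emph{frame of order $k$} is a map $\Phi_k(z)=z_k+2^{-k}\Lambda_kz$. Working \emph{in the frame} $\Phi_k$ means that a solution $g$ is replaced by $2^{-ka}g\circ\Phi_k$, and a source $F$ by $2^{-k(a+2)}F\circ\Phi_k$. We keep the same letters for the new functions, and the numbers $c_i$ keep their original meaning. In this frame $\OO_k$ is the unit ball of the norm
\[
|h|_k:=(|h|^2+|\Lambda_kh|^2)^{1/2}.
\]
We let $x'$ denote the coordinates along $\Pi_k$. In the rest of this section, whenever a frame of order $k$ is used, the chain is assumed to be constant from the index $k$ on.

\begin{lemma}\label{Lframe}
Let $B$ be a fixed ball and $b_k:=\sum_i2^{-4\eta|i-k|}c_i(g)$. In the frame $\Phi_k$,
\[
\|g\|_{L^r(B)}+\|g\|_{H^{1/2}(B)}\le Cb_k,\qquad
\|g\|_{L^q(B)}\le Cb_k+C\|c_i(g)\|_{\ell^q(i\ge k)}.
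\]
At any time, the Cauchy data of $\sum_{i<k}g_i$ agree on a given ball with a pair $\mathbf w$ such that $\|\langle D'\rangle^n\mathbf w\|_\HH\le Cb_k$.
\end{lemma}

\begin{proof}
In the frame, \eqref{pieces} holds with $i-k$ in place of $i$ in the exponents. This gives the Lebesgue estimates.

Let $i<k$, and let $\mathbf g$ be the data of $g_i$. Then $\|\mathbf g\|_\HH\le C2^{(k-i)\sigma}c_i$. By \eqref{nest} their spectrum lies in $|\xi'|\le M:=C2^{(1-\vartheta)(i-k)}$. Multiply the part of $\mathbf g$ with $|\xi_1|\ge1$ by a cutoff in $x'$. By the Cauchy--Schwarz inequality, the Fourier transform of each component of the product is at most $C_l\langle\xi'\rangle^{-l}M^{(n-1)/2}$ times the $L^2_{\xi'}$ norm of that component of $\hat{\mathbf g}(\xi_1,\cdot)$, for every $l$. The part with $|\xi_1|\le1$ is bounded, with all derivatives, by $CM^{(n-1)/2}\log(2+1/M)\|\mathbf g\|_\HH$. We multiply it by a cutoff in $x$.

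Since $(n-1)/2-\sigma=a\ge20\eta$, the resulting pair $\mathbf w_i$ satisfies $\|\langle D'\rangle^n\mathbf w_i\|_\HH\le C2^{-4\eta(k-i)}c_i$. Summation proves the last assertion. It also shows that $g[t]$ is $O(b_k)$ in $H^{1/2}_{\rm loc}\times H_{\rm loc}^{-1/2}$, uniformly in $t$. This implies the bound in $H^{1/2}(B)$.
\end{proof}

\begin{proposition}\label{Psmall}
There is $\ve_1>0$ such that, if $g\in S$ and $\|c(g)\|_{\ell^q}\le\ve_1$, then the equation $v=g+\E f(v)$ has a solution in $S\cap L^q$ with $\omega_S(v,h)\le2\omega_S(g,h)$ for all $h$.

In a frame $\Phi_k$, let $\chi\in C_0^\infty(\{-2<t<0\})$, and suppose that $b:=\|v\|_{L^r(B_\chi)}$ is small in terms of $\chi$. Then the equation $y=g+\E(f(y)+\chi G(y))$ has a solution in $S\cap L^q$ with
\begin{equation}\label{ymod}
\omega_S(y,h)\le2\omega_S(g,h)+C_\chi b\min\{1,|h|\}^L .
\end{equation}
\end{proposition}

\begin{proof}
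Consider the functions $v$ with $\|v\|_S\le2\|g\|_S$ and $\omega_S(v,h)\le2\omega_S(g,h)$. They form a complete space in the metric of $L^r$. By Lemma~\ref{Lemb} they satisfy $\|v\|_{L^q}\le C\ve_1$. By Lemma~\ref{LS} and \eqref{Moser}, the map $v\mapsto g+\E f(v)$ is a contraction of this space into itself.

For the second equation put $y=v+w$, with $w=0$ for $t<-2$, and consider
\[
\mathcal Fw:=\E\big(f(v+w)-f(v)+\chi G(v+w)\big).
\]
We use the norm $\|w\|_*:=\sup_\tau e^{-R\min\{\tau,0\}}\|w\|_{L^r(t<\tau)}$, which is equivalent to that of $L^r$. On a time interval of length $1/R$, the map $y\mapsto\chi G(y)$ has Lipschitz constant $C_\chi R^{-\nu/q}$ from $L^r$ to $L^{r'}$, provided $\|y\|_{L^q}\le1$. Fix $R=R(\chi)$ large. By causality, $\mathcal F$ then has Lipschitz constant $1/2$ in $\|\cdot\|_*$ as long as $\|y\|_{L^q}$ is below a constant independent of $\chi$. Also $\|\mathcal F0\|_*\le C_\chi b$.

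We restrict $\mathcal F$ to the set where $\|w\|_*\le C_1b$, $\|w\|_S\le C_2b$, and \eqref{ymod} holds with a constant $C_3$. The constants are chosen in this order and depend on $\chi$. On this set $\|y\|_{L^q}\le C\ve_1+CC_3b$ by Lemma~\ref{Lemb}, which is small. Hence the first two conditions are preserved. Lemma~\ref{LM}, and Lemma~\ref{Lsm} with a large $M=M(\chi)$, give
\[
\omega_S(v+\mathcal Fw,h)\le\omega_S(g,h)+\tfrac12\omega_S(y,h)+C(\chi,C_1)\,b\min\{1,|h|\}^L .
\]
For $|h|>1$ we have used $\|\chi G(y)\|_{L^{r'}}\le C(\chi,C_1)b$. So the third condition is preserved too, and $\mathcal F$ has a fixed point.
\end{proof}

\section{Application to the Cauchy Problem. Proof of Theorem~\ref{T1}}\label{S4}

Fix $\bar x\in\R^n$ and let $\Phi_0(z):=(1,\bar x)+z$. In this frame the data are given at $t=-1$, and the unperturbed solution is $U$. We use the sets
\begin{gather*}
\CC:=\{t>-1.1,\ |x|<2-t\},\qquad\CC':=\{t>-1.1,\ |x|<\tfrac32-t\},\\
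A:=\CC\cap\{t<-\tfrac14\},\qquad\CC_J:=\CC\cap\{t<-2^{-J-4}\},\qquad B_0:=\{|z-(-\tfrac12,0)|<\tfrac1{10}\}.
\end{gather*}
Let $\Theta(t)$ be smooth, with $\Theta=0$ for $t\le-0.9$ and $\Theta=1$ for $t\ge-0.8$. Everything takes place in $\Phi_0(\CC)$, so we may cut off $\varphi$ outside $|x-\bar x|\le4$.

\begin{lemma}\label{Lstart}
In the frame $\Phi_0$, let $\chi\in C_0^\infty(\{-2<t<0\})$ equal $1$ on $A$. There are a free wave $v^0$ with $\|\langle D\rangle^\sigma v^0[0]\|_\HH\le C\ve$ and a solution $y\in S\cap L^q$ of $y=v^0+\E(f(y)+\chi G(y))$ with $y[-1]=\varphi$.
\end{lemma}

\begin{proof}
Let $g$ be the free wave with $g[-1]=\varphi$, and let $\E^\circ$ be the Duhamel operator starting from $t=-1$. It commutes with spatial translations. It satisfies Lemma~\ref{LS} and, for spatial $h$, Lemma~\ref{Lsm}, in whose proof one now mollifies in $x$ only.

We repeat the proof of Proposition~\ref{Psmall} for $\E^\circ$ with spatial increments $h$. The ellipsoids $\OO_i$ are replaced by the spatial balls of radius $2^{-i}$, and the weight is taken in $|t+1|$. This gives a solution of $y=g+\E^\circ(f(y)+\chi G(y))$ with $\|\Box y\|_{L^{r'}}\le C\ve$ and
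\[
\omega_{r'}(\Box y,h)\le C\omega_S(g,h)+C\ve\min\{1,|h|\}^L .
\]
The function $v^0:=g+(\E^\circ-\E)\Box y$ is a free wave. By \eqref{Str}, $\|\Delta_h^Lv^0[0]\|_\HH$ obeys the last bound. The description of Sobolev norms by differences finishes the proof.
\end{proof}

Let $v^0_j$ be the part of $v^0$ with $|\xi|\sim2^j$, and put
\[
\gamma_i:=\sum_{j\in\mathbb Z}2^{-\eta|i-j|}2^{j\sigma}\|v^0_j[0]\|_\HH,\qquad
\bar\gamma_k:=\Big(\sum_{i\ge k}\gamma_i^2\Big)^{1/2}.
\]
Since $\OO_i\subset\{|h|\le2^{-i}\}$, for every chain we have
\[
c_i(v^0)\le C\gamma_i,\qquad\|\gamma\|_{\ell^2}\le C\ve,\qquad\gamma_i\le2^{\eta|i-j|}\gamma_j .
\]

We now construct frames $\Phi_1,\Phi_2,\dots$ and sources $R_{-1},R_0,\dots\in L^{r'}$. The construction depends on arbitrary \emph{shifts} $\zeta_k\in\R^n$ with $|\zeta_k|\le1/100$. We say that it has \emph{reached the order $k$ with a constant $N\ge1$} if the following conditions hold.

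\begin{enumerate}
\item[(a)] The solution $u$ exists in a past subset of $\Phi_0(\CC)$ that contains $\Phi_k(\CC\cap\{t<-3/4\})$.
\item[(b)] For $-1\le j<k$ one has, in the frame $\Phi_j$,
\[
\omega_S(\E R_j,h)\le N\gamma_j\min\{1,|h|_j\}^{\sigma+4\eta}.
\]
For $j=-1$ the frame and the norm of order $0$ are meant.
\item[(c)] Let $v_k$ solve $v_k=v^0+\E\big(f(v_k)+\sum_{j<k}R_j\big)$. In the frame $\Phi_k$,
\[
v_k=u-U\ \text{ in }\CC\cap\{t<-0.9\},\qquad\sum_{j<k}R_j=(1-\Theta)G(u-U)\ \text{ in }\CC .
\]
\end{enumerate}

We always assume that $N\ve$ is small, and we continue the chain $\Lambda_0,\dots,\Lambda_k$ as a constant sequence. By (b) and \eqref{nest}, $c_i(\E R_j)\le CN\gamma_j2^{-3\eta|i-j|}$. Thus Proposition~\ref{Psmall} provides the function $v_k$, and
\begin{equation}\label{env}
\|v_k\|_{L^q}\le CN\ve,\qquad c_i(v_k)\le CN\gamma_i,\qquad
c_{k+i}(v_k)\le C\gamma_k(2^{\eta i}+N2^{-3\eta i})\quad(i\ge0).
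\end{equation}

Next apply the second part of that proposition in the frame $\Phi_k$, with $\chi=\Theta\chi_J$, where $\chi_J$ is a cutoff equal to $1$ on $\CC_J$. By Lemma~\ref{Lframe}, $b\le C_JN\gamma_k$. By (c) and uniqueness, $y=u-U$ in $\CC\cap\{t<-3/4\}$. Hence $U+y$ solves \eqref{NLW} in $\CC_J$ and extends $u$. So, whenever $N\gamma_k$ is small in terms of $J$, the solution exists in $\CC_J$, and Lemma~\ref{Lframe} gives
\begin{equation}\label{window}
\|u-U\|_{L^r(\CC_J)}+\|u-U\|_{H^{1/2}(\CC_J)}\le C_JN\gamma_k,\qquad
\|u-U\|_{L^q(\CC_J)}\le C_JN\bar\gamma_k .
\end{equation}
For $J=0$ we also record the consequence of \eqref{ymod},
\begin{equation}\label{yreg}
\omega_r(y,h)\le CN\gamma_k|h|_k^{\sigma-\eta},\qquad|h|_k\le1 .
\end{equation}
Let $\delta_k:=\|u-U\|_{L^r(A)}$, computed in the frame $\Phi_k$. Then $\delta_k\le CN\gamma_k$.

\begin{lemma}\label{Lstep}
There are $C_1\ge1$ and $c_0>0$ with the following properties. The construction reaches the order $0$ with the constant $C_1$. If it has reached the order $k$ with a constant $N$, then it reaches the order $k+1$ with $C_1N$. If, in addition, $\delta_k\le c_0N\gamma_k$, then it reaches the order $k+1$ with $N$.
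\end{lemma}

\begin{proof}
We work in the frame $\Phi_k$. Let $\pi$ minimize $\|u-U_\pi\|_{L^r(B_0)}$ in a small fixed closed neighbourhood of zero. Then $|\pi|\le C\delta_k$. Let $\Lambda$ be the pure boost with velocity $\nabla\pi$, and define
\begin{equation}\label{next}
\Phi_k^{-1}\Phi_{k+1}(z):=(\pi(\zeta_k),\zeta_k)+\tfrac12\Lambda z .
\end{equation}
In the new frame $U_\pi$ becomes $U$. The chain condition holds because $N\ve$ is small. The map \eqref{next} sends $\CC$ into $\CC'\cap\{t>-0.6\}$, and it sends $\CC\cap\{t<-3/4\}$ into $A$. This gives (a).

Let $\Theta^+$ be the function $\Theta$ of the new frame. Let $\Xi$ be a smooth cutoff that equals $1$ for $|x|\le\frac32-t$ and $0$ for $|x|\ge\frac74-t$. We set
\[
\UU:=U+\Theta(t-0.1)(U_\pi-U),\qquad Y_k:=u-\UU,\qquad
R_k:=\Xi\,\Theta(1-\Theta^+)\big(\Box Y_k-f(Y_k)\big).
\]
The source $R_k$ is supported in $A$. By (c), we have in $\CC'$
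\[
\sum_{j\le k}R_j=(1-\Theta^+)\big(\Box Y_k-f(Y_k)\big).
\]
Also $v_{k+1}=v_k$ for $t<-0.9$. By uniqueness,
\begin{equation}\label{glue}
v_{k+1}=Y_k\quad\text{at those points of $\CC'$ where the time of the new frame is less than $-0.9$.}
\end{equation}
Since $\UU=U_\pi$ for $t\ge-0.7$, condition (c) holds for $k+1$.

It remains to check (b). We have $\Box Y_k-f(Y_k)=G_\UU(Y_k)+(f(\UU)-\Box\UU)$, and the last term is $O(\delta_k)$ in $A$ with all derivatives. Lemma~\ref{LM} and \eqref{yreg} give
\[
\|R_k\|_{L^{r_1}}\le C\delta_k,\qquad
\omega_{r_1}(R_k,h)\le CN\gamma_k|h|_k^{\sigma-\eta}\quad(|h|_k\le1).
\]
Apply Lemma~\ref{Lsm} with $M=|h|_k^{-(L-\sigma)/(2L)}$, and also Lemma~\ref{LS}. By the choice of $\eta$,
\[
\omega_S(\E R_k,h)\le C\min\{\delta_k,\ N\gamma_k|h|_k^{\sigma+5\eta}\}
\le C\delta_k^\theta(N\gamma_k)^{1-\theta}\min\{1,|h|_k\}^{\sigma+4\eta},
\]
where $\theta=\eta/(\sigma+5\eta)$. Both assertions about the order $k+1$ follow.

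For the order $0$ take $y$ and $\chi$ from Lemma~\ref{Lstart}. Put $u:=U+y$ in $A$ and $R_{-1}:=(1-\Theta)\chi G(y)$. By uniqueness, $y$ is the solution of Proposition~\ref{Psmall} with $g=v^0$. So it satisfies \eqref{yreg} with $k=0$ and $N=1$, and $R_{-1}$ is estimated in the same way as $R_k$.
\end{proof}

The minimality of $\pi$ will be used as follows. Work in a frame $\Phi_l$, with $N\gamma_l$ small in terms of $J\ge6$. By \eqref{next}, for some $|\zeta|\le1/50$,
\begin{equation}\label{Jsteps}
\Phi_l^{-1}\Phi_{l+J}(z)=(0,\zeta)+2^{-J}z+O_J(N\gamma_l)(1+|z|).
\end{equation}
So $(0,\zeta)+2^{-J}W$ contains the set $A$ of the frame $\Phi_{l+J}$ and the ball $B_0$ of the frame $\Phi_{l+J-1}$. On that ball, the profile of the frame $\Phi_{l+J}$ is at least as close to $u$ as any $U_\pi$ with $|\pi|$ small in terms of $J$. All norms of the difference of two profiles are comparable. Hence, for $X=L^r$ or $X=Z$,
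\begin{equation}\label{best}
\big(\|u-U\|_{X(A)}\text{ in the frame }\Phi_{l+J}\big)\le C\|(u-U_\pi)^{J,\zeta}\|_{X(W)},
\end{equation}
with $C$ independent of $J$.

\begin{proposition}\label{Pall}
There are $N$ and $\ve_0$ such that, for $\ve\le\ve_0$ and any shifts, the construction reaches every order with the constant $N$.
\end{proposition}

\begin{proof}
We shall choose $J$, then $N\ge C_1^{J+1}$, and then $\ve_0$. Lemma~\ref{Lstep} takes care of the orders up to $J$. Suppose that the order $k\ge J$ has been reached. It suffices to prove that $\delta_k\le c_0N\gamma_k$.

Work in the frame $\Phi_l$, $l=k-J$, and decompose $v_l=\sum g_i$ as in Lemma~\ref{Lemb}. Let $\mathbf w$ be the sum of the pair provided by Lemma~\ref{Lframe} at $t=-1$ and of the pairs $g_{l+i}[-1]$ with $1\le2^{4\eta i}\le N$. Let $\mathbf v$ be the sum of the pairs $g_{l+i}[-1]$ with $2^{4\eta i}>N$. For $i\ge0$ the spectrum of $g_{l+i}$ lies in $|\xi'|\le C2^i$. Thus \eqref{env} gives
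\[
\|\langle D'\rangle^{\sigma+2\eta}\mathbf w\|_\HH\le CN\gamma_l,\qquad\|\mathbf v\|_\HH\le C\gamma_l .
\]
Note that the second bound does not contain $N$. By (c), $(u-U)[-1]=\mathbf w+\mathbf v$ for $|x|<3$.

Let $\phi$ solve \eqref{lin} with $\phi[-1]=\mathbf w$. We have $(\Box-V)(u-U-\phi)=H(u-U)$. Hence \eqref{Str}, Gronwall's inequality and \eqref{window} yield
\[
\|u-U-\phi\|_{L^r(\CC_J\cap\{t>-1\})}\le C_J\gamma_l\big(1+N(N\ve)^\nu\big).
\]
Let $g$ be the free wave of Proposition~\ref{Plin}. Define $\rho$ by $(n+1)/\rho=a-2\eta$. By \eqref{aniso}, $\|g\|_{L^\rho}\le CN\gamma_l$, and so
\[
\|g^{i,\zeta}\|_{L^r(B^*)}\le C2^{-2\eta i}N\gamma_l .
\]
We combine these bounds with Proposition~\ref{Plin}, \eqref{Upi} and \eqref{best}. Since $\gamma_l\le2^{\eta J}\gamma_k$, we arrive at
\[
\delta_k\le\Big(C2^{-\eta J}+\frac{C_J}N+C_J(N\ve)^\nu\Big)N\gamma_k .
\]
The successive choices of $J$, $N$ and $\ve_0$ make each of the three terms less than $c_0/3$.
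\end{proof}

From now on $N$ is fixed and is absorbed in the constants.

\medskip\noindent
{\bf Completion of the proof of Theorem~\ref{T1}.}
For any shifts, the sets $\Phi_k(\CC)$ decrease and have diameter at most $C2^{-(1-\vartheta)k}$. They shrink to a point $z_*$. By \eqref{next} and the slow variation of $\gamma_k$, its coordinates in the frame $\Phi_k$ satisfy
\begin{equation}\label{tip}
|t|\le C\gamma_k,\qquad|x|\le1/40 .
\end{equation}
Let $\beta_k$ be the velocity of $\Lambda_k$. Then $\operatorname{dist}(\beta_k,\beta_{k+1})\le C\gamma_k$, which is the first estimate of the theorem. In the frame $\Phi_k$ we have $U_{z_*,\beta_k}=U+O(\gamma_k)$ on $A$.

Given $z\in I(z_*)$, let $j$ be the last order in whose frame the time of $z$ exceeds $-1$. Then $z$ lies in the set described in \eqref{glue} with $k=j$. In particular, $u$ exists in $I(z_*)$. By causality, $v_i=Y_j$ in that set for all $i>j$.

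If $z\in I_k\setminus I_{k+1}$, then $k-2\le j\le k$, and $Y_j=u-U_{z_*,\beta_k}+O(\gamma_k)$ at $z$ in the frame $\Phi_k$. Therefore
\[
\sum_k\|u-U_{z_*,\beta_k}\|_{L^q(I_k\setminus I_{k+1})}^q
\le C\sup_i\|v_i\|_{L^q}^q+C\sum_k\gamma_k^q\le C\ve^q .
\]
It follows that $u\notin L^q(I(z_*))$. So $z_*$ lies on the graph of $T$, and its time is $1+O(\ve)$ by \eqref{tip}.

It remains to steer $z_*$ to a prescribed timelike line. Let $\mathcal N_J$ be a maximal $2^{-J}/400$-separated subset of the ball $|\zeta|\le1/100$. Suppose that, in the frame $\Phi_k$, the line meets $t=0$ at a point $\zeta^*$ of this ball. Choose $\zeta_k\in\mathcal N_J$ nearest to $\zeta^*$, and let the next $J-1$ shifts vanish. We call this a \emph{$J$-move}.

For a $J$-move, \eqref{Jsteps} holds with $l=k$ and $\zeta=\zeta_k$, for every $J\ge1$. The line is timelike in every frame. So in the frame $\Phi_{k+J}$ it meets $t=0$ at a distance at most $1/400+C_J\gamma_k$ from the origin. This is less than $1/200$ when $\gamma_k$ is small in terms of $J$.

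In particular, $1$-moves can be repeated forever, and the point $z_*$ then lies on the line. We apply this to the lines $x=x_0$ with $|x_0-\bar x|\le1/100$. Since $\bar x$ is arbitrary, the theorem follows. \hfill$\square$

\medskip\noindent
{\bf Proof of Corollary~\ref{Cor}.}
By uniqueness, $u$ is even with respect to $x_0$. As long as $|\beta_k|$ is below a small absolute constant, both $U_{z_*,\beta_k}$ and $U_{z_*,-\beta_k}$ are therefore within $C\gamma_k$ of $u$ in $L^r(B_0)$, in the frame $\Phi_k$. This forces $|\beta_k|\le C\gamma_k$. By induction that bound holds for all $k$. So $\beta_k$ can be replaced by $0$ in the profiles of Theorem~\ref{T1}. \hfill$\square$

\section{Decay Estimates in the Critical Norm. Proof of Theorem~\ref{T2}}\label{S5}

For a frame obtained in Section~\ref{S4}, let $\Gamma(\Phi_k):=\|u-U\|_{Z(A)}$, computed in that frame. Applying Lemma~\ref{Lemb} with the trivial chain to the function $y$ of Lemma~\ref{Lstart}, we get $\Gamma(\Phi_0)\le C\|\gamma\|_{\ell^2}\le C\ve$.

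For large $k$ we do not know that $\Gamma(\Phi_k)$ is small. We shall not need this, because the estimates below are linear in $\Gamma$.

\begin{lemma}\label{Ltame}
Let $\bar\gamma_k$ be small in terms of $J$. In the frame $\Phi_k$,
\begin{equation}\label{tame}
\|u-U\|_{Z(\CC_J)}\le C_J\Gamma(\Phi_k).
\end{equation}
In $\CC_J\cap\{t>-3/4\}$ one has $u-U=\phi+e$, where $\phi$ solves \eqref{lin} and
\[
\|\langle D\rangle^\sigma\phi[-1]\|_\HH\le C\Gamma(\Phi_k),\qquad
\|\phi[-1]\|_\HH\le C\gamma_k,\qquad
\|e\|_{Z(\CC_J)}\le C_J\bar\gamma_k^{\,\nu}\,\Gamma(\Phi_k).
\]
\end{lemma}

\begin{proof}
Put $y=u-U$. We use Stein's extension operators for $A$ and $\CC_J$, followed by cutoffs. They are bounded in all Lebesgue and Sobolev spaces simultaneously \cite[Ch.~VI]{Ste}. Let $\tilde y$ be the extension of $y|_A$. In $\CC_J$,
\[
y=(1-\Theta)y+\phi+e,\qquad\phi:=\E_V[\Box,\Theta]\tilde y,\qquad e:=\E_V(\Theta H(y)).
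\]
By Lemma~\ref{Lloc}, $\|y-e\|_{Z(\CC_J)}\le C_J\Gamma(\Phi_k)$. For $t>-0.8$ the function $\phi$ solves \eqref{lin}. Continue it from there back to $t=-1$ as a solution of \eqref{lin}. The two bounds for its data follow from Lemma~\ref{Lloc} and \eqref{window}.

Let $\mathcal K_\rho(\tau,\cdot)$ be the $K$-functional of the pair $(L^\rho(\CC_J),W^{L,\rho}(\CC_J))$. In the whole space, the corresponding functional of $g$ at $\tau^L\le1$ is equivalent to $\sup_{|h|\le\tau}\omega_\rho(g,h)+\tau^L\|g\|_{L^\rho}$. Apply Lemma~\ref{LM} to the extension of $y$ from $\CC_J$. Together with Lemma~\ref{Lloc} and \eqref{window}, this gives
\[
\mathcal K_r(\tau,e)\le C_J\mathcal K_{r'}(\tau,H(y))\le C_J\bar\gamma_k^{\,\nu}\,\mathcal K_r(\tau,y).
\]
These quantities are finite. Hence $\mathcal K_r(\tau,y)\le2\mathcal K_r(\tau,y-e)$, and so
\[
\|H(y)\|_{B^\sigma_{r',2}(\CC_J)}\le C_J\bar\gamma_k^{\,\nu}\,\Gamma(\Phi_k).
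\]
Lemma~\ref{Lloc} now gives the bound for $e$, and \eqref{tame} follows.
\end{proof}

In particular, $\Gamma(\Phi_{k+1})\le C\Gamma(\Phi_k)$, so all these numbers are finite. The next proposition says that only a bounded number of the $J$-moves can fail to reduce $\Gamma$.

\begin{proposition}\label{Ptree}
Let $m:=\max\{q,2n\}$. There is $C_*\ge1$, independent of $J\ge6$, with the following property. If $\bar\gamma_k$ is small in terms of $J$, then the frames $\Phi^\zeta_{k+J}$, $\zeta\in\mathcal N_J$, obtained from $\Phi_k$ by $J$-moves satisfy
\[
\sum_{\zeta\in\mathcal N_J}\Gamma(\Phi^\zeta_{k+J})^m\le C_*^m\,\Gamma(\Phi_k)^m .
\]
\end{proposition}

\begin{proof}
Write $\Gamma=\Gamma(\Phi_k)$, and apply Proposition~\ref{Plin} to the function $\phi$ of Lemma~\ref{Ltame}. The affine function obtained satisfies $|\pi|\le C_J\min\{\gamma_k,\Gamma\}$. By \eqref{Upi} and \eqref{best},
\[
\Gamma(\Phi^\zeta_{k+J})\le C\|g^{J,\zeta}\|_{Z(B^*)}
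+C\sum_{i=1}^J2^{i-J}\|g^{i,\zeta}\|_{L^q(B^*)}+(C2^{-J}+C_J\bar\gamma_k^{\,\nu})\Gamma .
\]
We estimate the $\ell^m(\mathcal N_J)$ norms of the three terms. The net has at most $C2^{nJ}$ points, so the last term contributes at most $C\Gamma$ when $\bar\gamma_k$ is small.

By \eqref{aniso}, $\|g\|_{L^q}\le C\Gamma$. The balls $(0,\zeta)+2^{-i}B^*$ overlap at most $C2^{n(J-i)}$ times. So the second term contributes at most $C\sum_i2^{(i-J)(1-n/m)}\Gamma\le C\Gamma$.

For the first term note that the data of $g^{J,0}$ are $O(\Gamma)$ in $\dot H^s\times\dot H^{s-1}$. The part of this wave with $|\xi|\le1$ is $O(\Gamma)$ in $L^q$, with all derivatives. The other part is $O(\Gamma)$ in $Z(\{|t|<50\})$. The functions $g^{J,\zeta}$ are translates of $g^{J,0}$ by a $1/400$-separated set of vectors. The local norms of the first part are summable in $\ell^q$. For the second part, the local $H^s$ norms are summable in $\ell^2$. Its local $B^\sigma_{r,2}$ norms are summable in $\ell^r$, by Minkowski's inequality for the $K$-functionals. Each of these sums is $O(\Gamma)$, and $m\ge q>r>2$.
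\end{proof}

\noindent
{\bf Completion of the proof of Theorem~\ref{T2}.}
It suffices to consider $|x_0-\bar x|\le1/100$. Given $d>0$, choose $J\ge6$ with
\[
(2C_*)^m2^{-Jd/2}\le\tfrac12 .
\]
Since $\bar\gamma_k\to0$, there is $k_0$ such that Proposition~\ref{Ptree} and the steering by $J$-moves apply for all $k\ge k_0$.

Consider all frames obtained by $k_0$ $1$-moves followed by $l$ $J$-moves. We call them the frames of generation $l$. The sum of $\Gamma^m$ over this generation is at most $C_{k_0}\ve^mC_*^{ml}$. Call a frame of generation $l$ \emph{bad} if $\Gamma>2^{-l}\sqrt\ve$. There are at most $C_{k_0}\ve^{m/2}(2C_*)^{ml}$ bad frames in that generation. For each of them $\Phi(\CC)$ has diameter at most $C2^{-Jl/2}$. Thus
\begin{equation}\label{cover}
\sum_{\Phi\text{ bad, of generation }l}(\operatorname{diam}\Phi(\CC))^d\le C_{k_0,d}\,\ve\,2^{-l}.
\end{equation}
Therefore the points $x_0$ that lie in the projections of infinitely many of these sets form a set of $d$-dimensional Hausdorff measure zero.

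Take any other $x_0$ and steer the construction to the line $x=x_0$. All but finitely many frames along the way are not bad. By \eqref{tame}, $\Gamma(\Phi_k)\le C_02^{-k/J}$ for all $k$, where $C_0$ may depend on $x_0$. In \eqref{next} we have $|\pi|\le C\Gamma(\Phi_k)$. Hence $\Lambda_k$ converges at the same rate to a Lorentz transformation. Let $\beta$ be its velocity, so that $|\beta|<1$. The first bound in \eqref{tip} improves to $C_02^{-k/J}$. For large $k$ we obtain, in the frame $\Phi_k$,
\[
\|u-U_{z_*,\beta}\|_{Z(A)}\le C_02^{-k/J}.
\]

The sets $\Phi_k(A)$ cover $I(z_*)$, and the $\Lambda_k$ are bounded. Summation therefore gives the $L^q$ estimate in \eqref{rate} with $\alpha=1/J$. After rescaling, a fixed neighbourhood of $\{t=-1,\ |x|\le1\}$ is covered by boundedly many of these sets, with $2^{-k}\sim\varrho$. So $y_\varrho$ is $O(\varrho^\alpha)$ in the space $Z$ of that neighbourhood. Let $\chi$ be a cutoff supported there and equal to $1$ near $\{t=-1,\ |x|\le1\}$. By Lemma~\ref{LM},
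\[
\Box(\chi y_\varrho)=[\Box,\chi]y_\varrho+\chi\big(f(U_{0,\beta}+y_\varrho)-f(U_{0,\beta})\big)
\]
is $O(\varrho^\alpha)$ in $H^{s-1}+B^\sigma_{r',2}$. Lemma~\ref{Lloc} gives the Sobolev estimate in \eqref{rate} for small $\varrho$. For the remaining $\varrho$ the same argument, applied to $u$ on the finitely many sets $\Phi_k(A)$ involved, gives a bound, and we enlarge $C_0$.

Next let $k=k_0+lJ$, $l\ge1$. In the frame $\Phi_k$ the line $x=x_0$ meets $t=0$ within $1/200$ of the origin. Since the $\Lambda_k$ are bounded, there is $c>0$ such that the vertical lines through the points $x$ with $|x-x_0|\le c2^{-k}$ meet this plane within $1/100$ of the origin. We can steer to each of them from $\Phi_k$. By \eqref{tip},
\[
|T(x)-T(x_0)-\beta_k\cdot(x-x_0)|\le C\gamma_k2^{-k},\qquad|x-x_0|\le c2^{-k}.
\]
Thus $T$ is differentiable at $x_0$ and $\nabla T(x_0)=\beta$.

Let $\Sigma$ be the set of points where the first assertion of the theorem fails. We have shown that its $d$-dimensional measure is zero for every $d>0$. So its Hausdorff dimension is zero.

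Finally, if $\ve$ is small in terms of $d$, we can take $k_0=0$. We remove the projections of the sets $\Phi(\CC)$ for all bad frames. By \eqref{cover} their union has content at most $C_d\ve$. For the remaining points, $\Gamma(\Phi_k)\le C_d\sqrt\ve\,2^{-k/J}$ for all $k\ge0$. Then $|\beta|\le C_d\sqrt\ve$, and the preceding argument applies at all scales with $C_0=C_d\sqrt\ve$. \hfill$\square$

\end{document}
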